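\documentclass[11pt]{amsart}

\title[No local collapsing at infinite time]{No local collapsing at infinite time and the volume growth of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{ppr}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{crly}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dTV}{d_{TV}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
We prove a no local collapsing theorem for the Ricci flow on a closed manifold whose constant does not depend on time: a region that looks $k$-dimensional at the scale $\sqrt t$ has volume at least $ct^{k/2}$. The proof is based on a new monotone entropy with two scales. We then show, in all dimensions and without any assumption on curvature or diameter, that the fundamental group forces the volume of an immortal solution to grow. The volume is at least $c\sqrt t$ unless the group is virtually nilpotent, and its upper growth exponent is at least $1/6$ unless the group is virtually abelian. All these exponents are sharp.
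\end{abstract}

\maketitle

\section{Introduction}

Perelman's no local collapsing theorem \cite{perelman} makes it possible to take limits of rescaled Ricci flows at a finite singular time. Its constant depends on the length of the time interval, and for an immortal solution, that is, one defined for all $t\ge 0$, the blowdown metrics $g(t)/t$ may well collapse. When $|Rm|\le C/t$, Lott \cite{lott1} showed that they still subconverge as Riemannian groupoids. Hilaire \cite{hilaire2} developed the Ricci flow and the $\F$-functional on such groupoids. The passage to the limit, however, forgets the size of the collapsed directions, and it is not available without a curvature bound.

This paper asks how much a Ricci flow can collapse as $t\to\infty$. The answer is that the fibers of the collapse keep a definite volume in the \emph{unrescaled} metric. Throughout, $M$ is a closed connected $n$-manifold, $V(t)$ is the volume of $(M,g(t))$, and the heat equation is $\partial_t u=\Delta_{g(t)}u$.

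\begin{thm}\label{nlc}
Let $g(t)$, $t\in[0,T)$, $T\le\infty$, be a Ricci flow on $M$, and let $1\le k\le n$ and $0<\epsilon\le 1$. There are constants $\delta=\delta(n)>0$ and $c=c(g(0),\epsilon)>0$ such that the following holds for every $t\in[1,T)$.
\begin{enumerate}
\item[(a)] Let $B$ be a ball of radius $r\ge\epsilon\sqrt t$ in $(M,g(t))$. Suppose that $|Ric|\le r^{-2}$ on $B$, and that $B$ is $\delta r$-close, in the pointed Gromov-Hausdorff sense, to the ball of radius $r$ in $\R^k$. Then $\vol(B)\ge ct^{k/2}$.
\item[(b)] Let $(1+\epsilon)t\le t'\le 2t$ and $t'<T$. Suppose that $u_1,\dots,u_k$ solve the heat equation on $M\times[t,t']$, that $|\nabla u_i|\le1$ at time $t$, and that $|du_1\wedge\dots\wedge du_k|\ge\epsilon$ at one point at time $t'$. Then $V(t)\ge ct^{k/2}$.
\end{enumerate}
\end{thm}

Suppose for instance that $|Rm|\le C/t$ and that $(M,g(t_i)/t_i,x_i)$ converges to a Riemannian groupoid whose space of orbits has dimension $k\ge1$. Applying (a) near a regular orbit, we see that the balls $B(x_i,\sqrt{t_i})$ have volume at least $ct_i^{k/2}$. Part (b) detects $k$ macroscopic directions by means of the heat equation, and it needs no curvature bound. We use it to prove a statement about all immortal solutions.

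\begin{thm}\label{growth}
Let $g(t)$ be an immortal Ricci flow on $M$. There is a constant $c>0$ with the following properties.
\begin{enumerate}
\item $V(t)\ge c$ for all $t$.
\item If $\pi_1(M)$ is not virtually abelian, then $\displaystyle\limsup_{t\to\infty}\frac{\log V(t)}{\log t}\ge\frac16$.
\item If $\pi_1(M)$ is not virtually nilpotent, then $V(t)\ge c\sqrt t$ for all $t$.
\end{enumerate}
\end{thm}

The exponents $0$, $\frac16$ and $\frac12$ do not depend on $n$. They are those of the three-dimensional geometries $\R^3$, Nil and Sol, and they are attained in every dimension $n\ge3$. Part (1) follows at once from a computation of Feldman, Ilmanen and Ni \cite{fin} and is included for comparison. It already excludes collapse for the immortal solutions with bounded curvature and diameter studied in \cite{hilaire1,huang}. Part (2) is deduced from a sharp bound in terms of cup products, Theorem \ref{cup}. We do not know whether the upper limit in (2) can be replaced by a lower limit.

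Theorem \ref{nlc} comes from a monotonicity formula. For a probability measure $\nu=e^{-f}d\mu_g$, put
\[
H(\nu)=\int_M f\,d\nu,\qquad \F(\nu)=\int_M\left(R+|\nabla f|^2\right)d\nu .
\]
A finite partition of unity $p=(p_a)$ by smooth positive functions cuts $\nu$ into probability measures $\nu_a=p_a\nu/m_a$, where $m_a=\int p_a\,d\nu$. Define $\sigma=\sigma(t)\ge1$ by
\[
\sigma^2+3\sigma=t+4,
\]
and set
\begin{equation}\label{defE}
\E=(\sigma^2+\sigma)\F(\nu)-H(\nu)+2\sum_a m_a\big(\sigma\F(\nu_a)+H(\nu_a)\big).
\end{equation}
Up to a bounded function of $t$, this equals $\mathcal W_+(\nu,\sigma^2+\sigma)+2\sum_a m_a\mathcal W(\nu_a,\sigma)$, where $\mathcal W_+$ is the expander entropy of \cite{fin} and $\mathcal W$ is Perelman's entropy. So the whole measure is examined at the length scale $t^{1/2}$, and its pieces at the length scale $t^{1/4}$.

\begin{thm}\label{mono}
Suppose that $g$, $f$ and $p$ satisfy
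\begin{align}
\partial_t g&=-2Ric,\qquad \partial_t f=-\Delta f+|\nabla f|^2-R,\label{conj}\\
\partial_t p_a&=-\sigma'\Delta p_a+(1+\sigma')\langle\nabla f,\nabla p_a\rangle .\label{peq}
\end{align}
Let $Q=\sum_a p_a^{-1}dp_a\otimes dp_a$. Then
\begin{align*}
\frac{d\E}{dt}={}&2(t+4)\int_M\Big|Ric+\nabla^2f+\frac{1+\sigma'}{\sigma+3}\,Q\Big|^2d\nu
+\frac{4\sigma(\sigma+1)\sigma'^2}{\sigma+3}\int_M|Q|^2d\nu\\
&+4\sigma\sigma'\sum_a\int_M|\nabla^2\log p_a+Q|^2p_a\,d\nu\ \ge\ 0 .
\end{align*}
\end{thm}

Earlier functionals adapted to collapse are defined on the base of a flow with continuous local symmetries. See Lott \cite{lott2} for abelian symmetry, Gindi \cite{gindi} for nilpotent symmetry, and Hilaire \cite{hilaire2} for groupoids. In $\E$ the partition of unity takes the place of the base, so that no symmetry and no limit space is needed. In dimension three much finer information on the long-time behavior is available; see \cite{lott2,lott3}.

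Our applications borrow several ideas. The heat kernel estimates are those of Hein and Naber \cite{heinnaber} and Bamler \cite{bamler}. The way we obtain an almost splitting map in the proof of Theorem \ref{nlc}(b) is close to the construction of splitting maps from the Fisher metric by Chow and Koirala \cite{chowkoirala}. Virtual nilpotency is derived from a doubling property, as in the approach of Breuillard, Green and Tao \cite{bgt} to the Margulis lemma. The heat flow of closed one-forms was used by Ilmanen and Knopf \cite{ilmanenknopf} to bound lengths from below.

Section 2 recalls the facts about conjugate heat flows that we need. Theorem \ref{mono} is proved in Section 3 and Theorem \ref{nlc} in Section 4. Sections 5 and 6 contain parts (3) and (2) of Theorem \ref{growth}. An appendix lists the examples which show sharpness.

\section{Conjugate heat flows}

In Subsection 2.1 we review Perelman's formulas and their consequences for immortal solutions. In Subsection 2.2 we turn to the conjugate heat kernel. We write $\Box=\partial_t-\Delta$, and $d\mu_t$ for the Riemannian measure of $g(t)$. Since $R\ge -n/2t$, every nonnegative solution $u$ of the heat equation on $M$ satisfies
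\begin{equation}\label{mass}
\int_M u\,d\mu_t\le (t/s)^{n/2}\int_M u\,d\mu_s\qquad(0<s\le t).
\end{equation}
In particular $V(t)\le(t/s)^{n/2}V(s)$.

\subsection{Perelman's formulas}
A \emph{conjugate heat flow} is a family of probability measures $\nu_t=e^{-f}d\mu_t$ satisfying (\ref{conj}). For any function $u$ we then have $\frac{d}{dt}\int u\,d\nu_t=\int\Box u\,d\nu_t$. We use the notation
\[
A=Ric+\nabla^2f,\qquad \dv_f=\dv-\iota_{\nabla f},\qquad \Delta_f=\dv_f\circ\, d,
\]
and $\|\cdot\|$ denotes the norm of $L^2(\nu_t)$. By \cite[Section 1]{perelman} and \cite[Section 1]{fin},
\begin{equation}\label{HF}
\frac{dH}{dt}=-\F,\qquad \frac{d\F}{dt}=2\|A\|^2\ge\frac2n\F^2 .
\end{equation}
The operator $D_t=\partial_t-\mathcal L_{\nabla f}$ is the time derivative after pulling back by a family of diffeomorphisms, and
\begin{equation}\label{gauge}
D_tg=-2A,\qquad D_t\nu=0 .
\end{equation}
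By Jensen's inequality, $H(\nu)$ is at most the logarithm of the volume of the support of $\nu$.

An immortal solution carries a conjugate heat flow defined for all $t\ge0$, and (\ref{HF}) forces $-n/2t\le\F(\nu_t)\le0$; see \cite[Section 1]{fin}. Hence $\log V(t)\ge H(\nu_t)\ge H(\nu_0)$, which is Theorem \ref{growth}(1). Integrating $\F'=2\|A\|^2$ and $(t\F+H)'=2t\|A\|^2$, we also get
\begin{equation}\label{Abounds}
\int_T^\infty\|A\|^2dt\le\frac{n}{4T},\qquad 2\int_0^Tt\|A\|^2dt\le\log V(T)-H(\nu_0).
\end{equation}

\subsection{The conjugate heat kernel}
Everything in this subsection holds both on $M$ and on its universal cover, where the flow is complete with bounded geometry on compact time intervals. For $s<t$, let $\nu_{x,t;s}=K(x,t;\cdot,s)\,d\mu_s$ be the conjugate heat kernel measure. A bounded solution of the heat equation satisfies $u(x,t)=\int u\,d\nu_{x,t;s}$ and
\begin{equation}\label{bochner}
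\Box|\nabla u|^2=-2|\nabla^2u|^2 .
\end{equation}
Since $\Box u^2=-2|\nabla u|^2$, the variance of $u(\cdot,s)$ under $\nu_{x,t;s}$ is $2\int_s^t\!\int|\nabla u|^2d\nu_{x,t;s'}\,ds'$. The inner integral is nonincreasing in $s'$ by (\ref{bochner}). Therefore
\begin{equation}\label{poincare}
2(t-s)|\nabla u|^2(x,t)\le\Var_{\nu_{x,t;s}}(u)\le2(t-s)\int|\nabla u|^2d\nu_{x,t;s}.
\end{equation}
The second inequality is the Poincar\'e inequality of \cite{heinnaber}; for the first, compare \cite{bamler,chowkoirala}. We also need the bound $\F(\nu_{x,t;s})\le\frac{n}{2(t-s)}$, which is the inequality $\mathcal W\le\mathcal N$ of \cite[Section 2.2]{heinnaber}.

Let $\dTV(\nu,\nu')=\sup_E|\nu(E)-\nu'(E)|$ be the total variation distance. By (\ref{poincare}), the map $x\mapsto\nu_{x,t;s}$ is continuous for $\dTV$. The next lemma says that $\nu_{x,t;s}$ is roughly uniform on a set of volume $e^H$, and that it depends slowly on its base point. Estimates of this kind are due to Bamler \cite{bamler}. We put $L=15\sqrt n$.

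\begin{lma}\label{kernel}
Let $t/2\le s<s'<t$. Write $\nu=\nu_{x,t;s}=e^{-f}d\mu_s$ and $H=H(\nu)$.
\begin{enumerate}
\item[(a)] $\int(|\nabla f|^2+R_+)\,d\nu\le n/(t-s)$, and $\nu(|f-H|>L)\le0.01$.
\item[(b)] There is a set $\Omega$ with $\nu(\Omega)\ge0.99$ and $\mu_s(\Omega)\le e^{H+L}$. Every set $E$ with $\nu(E)\ge\frac12$ satisfies $\mu_s(E)\ge\frac13e^{H-L}$.
\item[(c)] $|H-H(\nu_{x,t;s'})|\le\frac n2\log\frac{t-s}{t-s'}$.
\item[(d)] $\displaystyle\int \dTV(\nu_{y,s';s},\nu)^2\,d\nu_{x,t;s'}(y)\le\frac{n(t-s')}{2(s'-s)}$.
\end{enumerate}
\end{lma}

\begin{proof}
We have $R\ge-\frac{n}{2s}\ge-\frac n{2(t-s)}$. Together with the upper bound on $\F$, this gives the first claim of (a), and also $|\F(\nu)|\le\frac n{2(t-s)}$. The latter integrates to (c). By (\ref{poincare}) we get $\Var_\nu(f)\le2n$, and Chebyshev's inequality completes (a). For (b), take $\Omega=\{f\le H+L\}$ and consider $E\cap\{f\ge H-L\}$.

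For (d), let $w_y=K(y,s';\cdot,s)^{1/2}\in L^2(\mu_s)$. By duality, the first inequality in (\ref{poincare}) gives $\int(\partial_eK)^2K^{-1}d\mu_s\le\frac1{2(s'-s)}$ for each unit vector $e$ at $y$. Thus $\int|\nabla_yw_y|^2d\mu_s\le\frac n{8(s'-s)}$. We apply the Poincar\'e inequality to $y\mapsto w_y(z)$ and integrate in $z$. This yields
\[
\iint\|w_y-w_{y'}\|^2_{L^2(\mu_s)}\,d\nu_{x,t;s'}(y)\,d\nu_{x,t;s'}(y')\le\frac{n(t-s')}{2(s'-s)} .
\]
Now $\dTV(\nu_{y,s';s},\nu_{y',s';s})\le\|w_y-w_{y'}\|_{L^2(\mu_s)}$ and $\nu=\int\nu_{y',s';s}\,d\nu_{x,t;s'}(y')$. So (d) follows by convexity.
\end{proof}

\section{The $\E$-functional}

Given $\nu$ and $p$, we define
\[
I=\sum_a\int_Mp_a\log\frac{p_a}{m_a}\,d\nu,\qquad J=\sum_a\int_M\frac{|\nabla p_a|^2}{p_a}\,d\nu .
\]
Then $\sum m_aH(\nu_a)=H(\nu)-I$. Since $\sum\nabla p_a=0$, we also have $\sum m_a\F(\nu_a)=\F(\nu)+J$. Hence
\begin{equation}\label{E2}
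\E=(t+4)\F(\nu)+H(\nu)-2I+2\sigma J .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mono}]
Equation (\ref{peq}) says that $D_tp_a=-\sigma'\Delta_fp_a$. By (\ref{gauge}), the masses $m_a$ are constant, and an integration by parts gives $I'=\sigma'J$.

Let $h_a=\log p_a$. If the metric is fixed and $p_a$ is varied in the direction $\Delta_fp_a$, then $\int|\nabla h_a|^2p_a\,d\nu$ changes at the rate
\begin{multline*}
\int_M\big(2\langle\nabla h_a,\nabla\Delta_fh_a\rangle-\Delta_f|\nabla h_a|^2\big)p_a\,d\nu\\
=-2\int_M\big(|\nabla^2h_a|^2+A(\nabla h_a,\nabla h_a)\big)p_a\,d\nu ,
\end{multline*}
by the weighted Bochner formula. The variation $D_tg=-2A$ contributes $2\int\langle A,Q\rangle\,d\nu$ to $J'$. Therefore
\[
J'=2(1+\sigma')\int_M\langle A,Q\rangle\,d\nu+2\sigma'\sum_a\int_M|\nabla^2h_a|^2p_a\,d\nu .
\]
From $\sum p_a=1$ we get $\sum p_a\nabla^2h_a=-Q$, so that
\[
\sum_ap_a|\nabla^2h_a|^2=|Q|^2+\sum_ap_a|\nabla^2h_a+Q|^2 .
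\]
We now differentiate (\ref{E2}) using (\ref{HF}). The terms $-2I'$ and $2\sigma'J$ cancel, and $\E'$ is the $\nu$-integral of
\[
2(t+4)|A|^2+4\sigma(1+\sigma')\langle A,Q\rangle+4\sigma\sigma'|Q|^2+4\sigma\sigma'\sum_ap_a|\nabla^2h_a+Q|^2 .
\]
We have $t+4=\sigma(\sigma+3)$, $\sigma'=(2\sigma+3)^{-1}$ and $1+\sigma'=2(\sigma+2)\sigma'$. After completing the square in $A$, the coefficient of $|Q|^2$ is
\[
4\sigma\sigma'-\frac{2\sigma(1+\sigma')^2}{\sigma+3}
=\frac{4\sigma\sigma'^2}{\sigma+3}\Big((2\sigma+3)(\sigma+3)-2(\sigma+2)^2\Big),
\]
and the last bracket equals $\sigma+1$.
\end{proof}

The result is a logarithmic Sobolev inequality whose constant is uniform in time.

\begin{crly}\label{lsi}
There is a constant $C_0=C_0(g(0))$ with the following property. Let $t\in[0,T)$, and let $\psi$ and $\zeta_a$ be finitely many smooth functions with $\int\psi^2d\mu_t=1$ and $\sum\zeta_a^2=1$. Then, for $\nu=\psi^2d\mu_t$ and $p_a=\zeta_a^2$,
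\[
2I\le H(\nu)+(t+4)\int_M\left(4|\nabla\psi|^2+R\psi^2\right)d\mu_t+8\sqrt{t+4}\,\sum_a\int_M|\nabla\zeta_a|^2d\nu+C_0 .
\]
\end{crly}

\begin{proof}
We may assume that $\psi^2$ and the $p_a$ are positive: otherwise we add a small constant to them, normalize, and pass to the limit. The equations for $e^{-f}$ and $p_a$ are linear backward heat equations, so we can solve them on $[0,t]$ with the given final values. They preserve positivity and the conditions $\nu(M)=1$ and $\sum p_a=1$. At time zero we have $\sigma=1$, and (\ref{defE}) gives
\[
\E(0)\ge2\min R_{g(0)}-\log V(0)+2\inf(\F+H)=:-C_0 .
\]
The infimum is taken over probability measures on $(M,g(0))$, and it is finite by the logarithmic Sobolev inequality of this closed manifold. By Theorem \ref{mono}, $\E(t)\ge-C_0$. The claim follows from (\ref{E2}), since $\sigma\le\sqrt{t+4}$.
\end{proof}

\section{No local collapsing}

The idea is as follows. A $k$-dimensional region of size $t^{1/2}$ can be cut into about $t^{k/4}$ pieces of size $t^{1/4}$, and Corollary \ref{lsi} bounds its volume from below by the square of this number. Both parts of Theorem \ref{nlc} will follow from one precise version of this.

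\begin{ppr}\label{static}
For every $\Lambda\ge1$ there is $c=c(g(0),\Lambda)>0$ with the following property. Let $t\in[1,T)$, and let $\phi:M\to\R$ and $u:M\to\R^k$ be smooth, with $\int\phi^2d\mu_t=1$ and $|\nabla u_i|\le1$ on the support of $\phi$. Put $G=\det\langle\nabla u_i,\nabla u_j\rangle$, and suppose that
\[
\int_M\left(|\nabla\phi|^2+R_+\phi^2+|\nabla^2u|^2\phi^2\right)d\mu_t\le\frac\Lambda t,\qquad\int_MG\phi^2d\mu_t\ge\frac1\Lambda .
\]
Then the support of $\phi$ has volume at least $ct^{k/2}$.
\end{ppr}

\begin{proof}
In this proof $C$ depends only on $n$ and $\Lambda$. Let $\psi$ be the multiple of $G\phi$ with $\int\psi^2d\mu_t=1$, and let $\nu=\psi^2d\mu_t$. We have $\int G^2\phi^2d\mu_t\ge\Lambda^{-2}$, and on the support of $\phi$ we have $G\le1$ and $|\nabla G|\le C|\nabla^2u|$. Hence
\begin{equation}\label{Fpsi}
\int_M\left(4|\nabla\psi|^2+R\psi^2\right)d\mu_t\le C/t .
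\end{equation}

We first show that $\rho=u_*\nu$ is spread out, by the integration by parts familiar from Malliavin calculus. Let $Y_i=\sum_jb_{ij}\nabla u_j$, where $(b_{ij})$ is the adjugate of the matrix $(\langle\nabla u_i,\nabla u_j\rangle)$. Then $du_j(Y_i)=G\delta_{ij}$. For $\chi\in C_c^\infty(\R^k)$, we get
\[
\Big|\int_M(\partial_i\chi)(u)\,G^2\phi^2d\mu_t\Big|=\Big|\int_M\chi(u)\dv(G\phi^2Y_i)\,d\mu_t\Big|\le Ct^{-1/2}\sup|\chi| ,
\]
because $|\dv(G\phi^2Y_i)|\le C(|\phi||\nabla\phi|+|\nabla^2u|\phi^2)$. So $\rho$ is a function of bounded variation, with total variation at most $Ct^{-1/2}$. Let $q=k/(k-1)\in(1,\infty]$. By the Sobolev inequality,
\begin{equation}\label{rho}
\|\rho\|_{L^q(\R^k)}\le Ct^{-1/2}.
\end{equation}

Fix a smooth function $\zeta$ supported in $(-1,1)^k$ such that $\sum_{a\in\mathbb Z^k}\zeta(y-a)^2=1$ for all $y$. Put $\zeta_a=\zeta(t^{-1/4}u-a)$. Only finitely many $\zeta_a$ are not identically zero, and at most $2^k$ of them are nonzero at any point. It follows that
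\begin{equation}\label{IJ}
\sum_a\int_M|\nabla\zeta_a|^2d\nu\le Ct^{-1/2},\qquad I\ge-\sum_am_a\log m_a-k\log2 .
\end{equation}
The mass $m_a$ is at most the integral of $\rho$ over a cube $U_a$ of side $2t^{1/4}$. By H\"older's inequality, $m_a\le2t^{1/4}\|\rho\|_{L^q(U_a)}$. The cubes have bounded overlap, so (\ref{rho}) gives $\|(m_a)\|_{\ell^q}\le Ct^{-1/4}$. By Jensen's inequality,
\[
-\sum_am_a\log m_a\ge-k\log\|(m_a)\|_{\ell^q}\ge\frac k4\log t-C .
\]
We insert this, (\ref{Fpsi}) and (\ref{IJ}) into Corollary \ref{lsi}, and obtain
\[
\log\vol(\mathrm{supp}\,\phi)\ge H(\nu)\ge\frac k2\log t-C-C_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nlc}(a)]
We use the splitting maps of Cheeger and Colding \cite{cheegercolding}; see also \cite[Lemma 1.21]{cheegernaber}. Their result is that for each $\eta>0$ there is $\delta_1=\delta_1(n,\eta)>0$ with the following property. If a ball $B(x,\delta_1^{-1})$ has $Ric\ge-\delta_1$ and is $\delta_1$-close to the ball of the same radius in $\R^k$, then there is a harmonic map $u:B(x,2)\to\R^k$ with $|\nabla u_i|\le C(n)$, such that the average of
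\[
|\nabla^2u|^2+\sum_{i,j}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|
\]
over $B(x,2)$ is at most $\eta$.

Let $x$ be the center of $B$, take $\eta=\eta(n)$ small, and choose $\delta$ small compared with $\delta_1^2$. After rescaling, we obtain such a map on $B(x,2r_1)$, where $r_1=c(n)r$. Let $\phi$ be a cutoff function which is constant on $B(x,r_1)$, is compactly supported in $B(x,2r_1)$ and has $\int\phi^2d\mu_t=1$. By the Bishop-Gromov inequality, we can arrange that $\phi^2+r_1^2|\nabla\phi|^2\le C(n)/\vol B(x,2r_1)$. We divide $u$ by $C(n)$ and extend it smoothly from the support of $\phi$ to $M$. Then Proposition \ref{static} applies with $\Lambda=\Lambda(n,\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nlc}(b)]
Let $x$ be the point given by the hypothesis, and write $\nu_s=\nu_{x,t';s}=e^{-f}d\mu_s$. By (\ref{bochner}), we have $|\nabla u_i|\le1$ everywhere and
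\[
\int_t^{t'}\!\!\int_M|\nabla^2u|^2d\nu_s\,ds\le k/2 .
\]
Applying (\ref{bochner}) to linear combinations of the $u_i$, we see that the matrix $\int\langle\nabla u_i,\nabla u_j\rangle\,d\nu_s$ is nonincreasing in $s$. So its determinant is at least $\epsilon^2$.

Given $N\ge1$, there is a time $s$ such that $\tau=t'-s$ lies in $[e^{-N}(t'-t),\,t'-t]$ and $\tau\int|\nabla^2u|^2d\nu_s\le k/2N$. By (\ref{poincare}), each function $\langle\nabla u_i,\nabla u_j\rangle$ then has variance at most $4k/N$ under $\nu_s$. If $N=N(n,\epsilon)$ is large, it follows that $\int G\,d\nu_s\ge\epsilon^2/2$. By Lemma \ref{kernel}(a), Proposition \ref{static} applies at time $s$, with $\phi=e^{-f/2}$ and $\Lambda=\Lambda(n,\epsilon)$. Thus $V(s)\ge cs^{k/2}$. Finally $V(t)\ge2^{-n/2}V(s)$ by (\ref{mass}).
\end{proof}

\section{Small volume and the fundamental group}

From now on $g(t)$ is immortal. We first show that if $V(s)$ is much smaller than $\sqrt s$, then heat spreads over all of $M$ in a time much shorter than $s$.

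\begin{ppr}\label{mixing}
For each $\delta\in(0,\frac14]$ there is $c=c(g(0),\delta)>0$ such that, if $s\ge1$ and $V(s)\le c\sqrt s$, then
\[
\dTV(\nu_{x,t;s},\nu_{y,t;s})\le\delta\qquad\text{for all }x,y\in M\text{ and }t\ge(1+\delta)s .
\]
\end{ppr}

\begin{proof}
By the reproduction formula, we may take $t=(1+\delta)s$. Let $\tau=\delta s/3$ and $s'=s+2\tau$. Fix an integer $N>6^{1+n/2}e^{2L}$, and put $\epsilon=\delta/12N$.

Let $u$ be a solution of the heat equation that starts at time $s$ with values in $[0,1]$. By (\ref{poincare}), $|\nabla u|\le\tau^{-1/2}$ at time $s+\tau$. If $c$ is small, then (\ref{mass}) and Theorem \ref{nlc}(b) with $k=1$ show that $|\nabla u|\le\epsilon\tau^{-1/2}$ at time $s'$. Hence
\begin{equation}\label{smallvar}
\int_M\big(u(\cdot,s')-u(y,t)\big)^2d\nu_{y,t;s'}\le2\epsilon^2\qquad\text{for all }y\in M .
\end{equation}

Choose $x\in M$ which minimizes $H(\nu_{x,t;s})$, and call the minimum $H_0$. It suffices to prove that $\dTV(\nu_{x,t;s},\nu_{y,t;s})\le\delta/2$ for all $y$. If this fails, there is a path from $x$ along which this distance is at most $\delta/2$, with equality at the endpoint. Let $u$ start from the indicator function of a set that realizes the distance at the endpoint. The path contains points $y_1,\dots,y_N$ at which the values $u(y_j,t)$ are spaced $\delta/2N$ apart.

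Let $u_0$ start from the indicator function of the set $\Omega$ that Lemma \ref{kernel}(b) provides for $\nu_{x,t;s}$. Then $u_0(y_j,t)\ge0.99-\delta/2\ge\frac34$. The sets
\[
E_j=\big\{|u(\cdot,s')-u(y_j,t)|<\delta/4N\big\}\cap\big\{u_0(\cdot,s')\ge\tfrac12\big\}
\]
are disjoint. By (\ref{smallvar}), applied to $u$ and to $u_0$, we have $\nu_{y_j,t;s'}(E_j)\ge\frac12$. Lemma \ref{kernel}(b),(c) and the choice of $x$ give $\mu_{s'}(E_j)\ge3^{-1-n/2}e^{H_0-L}$. Using (\ref{mass}), we find
\[
\frac N2\,3^{-1-n/2}e^{H_0-L}\le\int_Mu_0\,d\mu_{s'}\le2^{n/2}e^{H_0+L}.
\]
This contradicts the choice of $N$.
\end{proof}

We combine this with a theorem of Breuillard, Green and Tao \cite[Corollary 11.2]{bgt}. It states that for every $K\ge1$ there is an integer $K'$ with the following property. If a group $\Gamma$ is generated by a finite symmetric set $S\ni1$, and if some finite set $X\supset S^{K'}$ satisfies $\#(X\cdot X)\le K\,\#X$, then $\Gamma$ is virtually nilpotent.

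\begin{proof}[Proof of Theorem \ref{growth}(3)]
Let $\delta=\delta(n)$ be small, and let $c$ be given by Proposition \ref{mixing}. Suppose that $V(s')\le c\sqrt{s'}$ for some $s'\ge1$. We must show that $\Gamma=\pi_1(M)$ is virtually nilpotent.

Put $t=(1+\delta)s'$ and $s=t/2$. Let $\pi:\tilde M\to M$ be the universal cover, and fix $\tilde x\in\tilde M$ and $x=\pi(\tilde x)$. The conjugate heat kernel measures $\tilde\nu_{z,t;s}$ of $\tilde M$ push forward to those of $M$. Write $\tilde\nu=\tilde\nu_{\tilde x,t;s}=e^{-\tilde f}d\mu_s$ and $\nu=\nu_{x,t;s}=e^{-f}d\mu_s$, and let $h=H(\tilde\nu)-H(\nu)$. The sets
\[
\Gamma_r=\{\gamma\in\Gamma:\dTV(\gamma_*\tilde\nu,\tilde\nu)\le r\}
\]
are symmetric, contain $1$, and satisfy $\Gamma_r\Gamma_{r'}\subset\Gamma_{r+r'}$.

\emph{Step 1: $\#\Gamma_{1/2}\le C(n)e^h$.} Let $Z\subset\tilde M$ be the set where $\tilde f\le H(\tilde\nu)+L$ and $f\circ\pi\ge H(\nu)-L$. By Lemma \ref{kernel}(a), $\tilde\nu(Z)\ge0.98$. Since $e^{-f(\pi z)}=\sum_\gamma e^{-\tilde f(\gamma z)}$, each orbit meets $Z$ in at most $e^{h+2L}$ points. Therefore
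\[
0.48\,\#\Gamma_{1/2}\le\sum_{\gamma\in\Gamma}\tilde\nu(\gamma^{-1}Z)\le e^{h+2L}.
\]

\emph{Step 2: $\#\Gamma_{1/4}\ge c(n)e^h$.} Define $s''\in(s,t)$ by $128n(t-s'')=s''-s$. By Lemma \ref{kernel}(d), the set
\[
Y=\{y\in\tilde M:\dTV(\tilde\nu_{y,s'';s},\tilde\nu)\le\tfrac18\}
\]
has $\tilde\nu_{\tilde x,t;s''}$-measure at least $\frac34$. Let $\Omega\subset M$ be the set that Lemma \ref{kernel}(b) provides for $\nu_{x,t;s''}$. Then $Y\cap\pi^{-1}(\Omega)$ has measure at least $\frac12$. By Lemma \ref{kernel}(b),(c), its volume at time $s''$ is at least $c(n)e^h$ times that of $\Omega$. So some orbit meets $Y$ in at least $c(n)e^h$ points. If $y$ and $\gamma y$ both lie in $Y$, then $\gamma\in\Gamma_{1/4}$ by the triangle inequality.

\emph{Step 3: $\Gamma_{6r}$ generates $\Gamma$, where $r=\sqrt{8n\delta}$.} For $z\in\tilde M$, let
\[
Y_z=\{y\in\tilde M:\dTV(\tilde\nu_{y,s';s},\tilde\nu_{z,t;s})\le r\}.
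\]
By Lemma \ref{kernel}(d), $\tilde\nu_{z,t;s'}(Y_z)\ge\frac34$. Proposition \ref{mixing} then gives $\nu_{x,t;s'}(\pi Y_z)\ge\frac12$, while $\nu_{x,t;s'}(\pi Y_{\tilde x})\ge\frac34$. So $Y_z$ meets $\gamma Y_{\tilde x}$ for some $\gamma$, and hence $\dTV(\tilde\nu_{z,t;s},\gamma_*\tilde\nu)\le2r$. This shows that the translates of the open set $U=\{z:\dTV(\tilde\nu_{z,t;s},\tilde\nu)<3r\}$ cover $\tilde M$. Since $\tilde M$ is connected, $\Gamma$ is generated by the elements $\gamma$ with $\gamma U\cap U\ne\emptyset$. These lie in $\Gamma_{6r}$.

By Steps 1 and 2, the set $X=\Gamma_{1/4}$ is finite and $\#(X\cdot X)\le K\,\#X$, where $K$ depends only on $n$. We choose $\delta$ so that $6rK'\le\frac14$, and apply the quoted theorem with $S=\Gamma_{6r}$.
\end{proof}

\section{Cup products and volume growth}

\begin{thm}\label{cup}
Let $g(t)$ be an immortal Ricci flow on $M$. Suppose that there are linearly independent classes $a_1,a_1',\dots,a_m,a_m'\in H^1(M;\R)$, $m\ge1$, with $\sum_ja_j\smile a_j'=0$. Then
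\[
\limsup_{t\to\infty}\frac{\log V(t)}{\log t}\ge\frac m{2m+4}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{growth}(2)]
By part (3), we may assume that $\pi_1(M)$ is virtually nilpotent. A finite cover has the same growth exponent, so we may assume that $\pi_1(M)$ is torsion-free, nilpotent and not abelian. By Nomizu's theorem \cite{nomizu}, its real cohomology ring is that of its Malcev Lie algebra $\mathfrak n$. Choose $\vartheta\in\mathfrak n^*$ which vanishes on $[\mathfrak n,[\mathfrak n,\mathfrak n]]$ but not on $[\mathfrak n,\mathfrak n]$. Then $d\vartheta$ is a nonzero element of $\Lambda^2H^1(\mathfrak n)$ that maps to zero in $H^2(\mathfrak n)$. We pull it back to $M$ and put it in normal form. Theorem \ref{cup} then applies for some $m\ge1$, and $\frac m{2m+4}\ge\frac16$.
\end{proof}

For the rest of this section, we assume that $V(t)=O(t^\kappa)$ with $0\le\kappa<\frac12$. We have to show that $\kappa\ge\frac m{2m+4}$. Fix a conjugate heat flow $\nu_t$ on $[0,\infty)$. The symbol $o(1)$ refers to large times, and $q$ always denotes a fixed number in $(1,2]$. Constants $C$ do not depend on $q$.

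Since $\nu_s=\int\nu_{x,t;s}\,d\nu_t(x)$, Proposition \ref{mixing} gives
\begin{equation}\label{mix}
\delta_q(s):=\sup_x\dTV(\nu_{x,qs;s},\nu_s)=o(1).
\end{equation}
If $\int w\,d\nu_s=0$, then (\ref{poincare}) and the Cauchy-Schwarz inequality show that
\begin{align*}
\|w\|^2&=\int_M\Big(\Var_{\nu_{x,qs;s}}(w)+\Big(\int_Mw\,d(\nu_{x,qs;s}-\nu_s)\Big)^2\Big)d\nu_{qs}(x)\\
&\le2(q-1)s\|dw\|^2+4\delta_q(s)\|w\|^2 .
\end{align*}
Since $q$ can be taken close to $1$, we get, uniformly in such $w$,
\begin{equation}\label{gap}
\|w\|^2\le o(1)\,s\,\|dw\|^2 .
\end{equation}

\subsection{Closed one-forms}
Let $\mathcal H$ be the space of solutions of $\partial_t\alpha=d\dv\alpha$ whose initial values are harmonic. The forms $\alpha(t)$ are closed and their cohomology classes are constant, so $\mathcal H\cong H^1(M;\R)$. Locally $\alpha$ is the differential of a solution of the heat equation, and hence $\Box|\alpha|^2=-2|\nabla\alpha|^2$. We put
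\[
E(t)=\|\alpha\|^2,\qquad S(t)=\sup_M|\alpha|^2,\qquad w=\dv_f\alpha .
\]
Both $E$ and $S$ are nonincreasing. We have $D_t\alpha=dw$, so that
\begin{equation}\label{Eprime}
E'=-2\|\nabla\alpha\|^2=2\int_MA(\alpha,\alpha)\,d\nu-2\|w\|^2 .
\end{equation}
Differentiating the identity $\int w\chi\,d\nu=-\int\langle\alpha,d\chi\rangle\,d\nu$ by means of (\ref{gauge}), we also get
\begin{equation}\label{wprime}
\frac d{dt}\|w\|^2=-2\|dw\|^2-4\int_MA(\alpha,dw)\,d\nu\le-\|dw\|^2+4S\|A\|^2 .
\end{equation}

\begin{lma}\label{forms}
For large $T$, uniformly in $\alpha\in\mathcal H$,
\[
S(T)\le(1+o(1))E(T),\qquad E(T)\le CE(2T),\qquad\int_T^{2T}\|w\|^2dt\le o(1)E(T),
\]
and
\[
\int_T^{qT}\|\nabla\alpha\|^2dt\le\big(C\sqrt{q-1}+o(1)\big)E(T).
\]
\end{lma}

\begin{proof}
We begin with a polynomial lower bound for $S$. If $\alpha\ne0$ has integer periods, then $\alpha=du$ for a surjective map $u:M\to\R/\mathbb Z$ which solves the heat equation. The function $\chi=\cos2\pi u$ has oscillation $2$ at every time, and $|\Box\chi|\le4\pi^2S$. Integrating against $\nu_{x,2t;s}$ over $s\in[t,2t]$ and using (\ref{mix}), we get $2\le o(1)+8\pi^2tS(t)$. Thus $S(t)\ge c/t$ for all such $\alpha$ and all large $t$.

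Now $\sqrt{S(t)}$ is a norm on $\mathcal H$. By Minkowski's theorem, its unit ball has volume at most $Ct^{b_1/2}$, where $b_1=\dim\mathcal H$. This ball is convex and contains the unit ball of $\sqrt{S(0)}$, so its diameter is also at most $Ct^{b_1/2}$. Hence, for all $\alpha\in\mathcal H$ and large $t$,
\begin{equation}\label{poly}
S(t)\ge ct^{-b_1}S(0).
\end{equation}

Let $q\le\sqrt2$. By (\ref{Eprime}) and (\ref{Abounds}), $\int_T^{qT}\|w\|^2dt\le CS(T)$. So $\|w\|^2\le\frac{CS(T)}{(q-1)T}$ at some time in $[T,qT]$. Integrating (\ref{wprime}) from that time, we find that $\int_{qT}^\infty\|dw\|^2dt\le\frac{CS(T)}{(q-1)T}$. Then (\ref{gap}) gives
\begin{equation}\label{wsmall}
\int_{qT}^{4T}\|w\|^2dt\le o(1)S(T).
\end{equation}
By (\ref{mix}), $S(q^2T)\le E(qT)+o(1)S(T)$. We estimate $E(qT)-E(q^4T)$ by means of (\ref{Eprime}), (\ref{Abounds}) and (\ref{wsmall}), and obtain
\begin{equation}\label{three}
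S(q^2T)\le E(q^4T)+\big(C_1\sqrt{q-1}+o(1)\big)S(T),\qquad C_1=C_1(n).
\end{equation}

For the moment, fix $q$ with $C_1\sqrt{q-1}<\frac18$ and $q^{2b_1}<2$, and put $S_j=S(q^{2j})$. By (\ref{three}), there is a $j_0$ such that $S_{j+1}\le S_{j+2}+\frac18S_j$ for all $j\ge j_0$ and all $\alpha$. So if $S_{j+1}>\frac12S_j$ holds for one $j\ge j_0$, it holds for all larger $j$. By (\ref{poly}), each $\alpha\ne0$ satisfies it for some $j\ge j_0$. The condition is open in $\alpha$ and the unit sphere of $\mathcal H$ is compact, so one $j$ works for all $\alpha\neq0$. Consequently $S(T)\le CS(4T)$ for large $T$, uniformly in $\alpha$.

Inserting this into (\ref{three}) and letting $q$ tend to $1$, we get the first assertion, and with it the second. The third now follows from (\ref{wsmall}), and the last from (\ref{Eprime}) and (\ref{Abounds}).
\end{proof}

\subsection{A primitive of the cup product}
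Let $\alpha_j,\alpha_j'\in\mathcal H$ represent $a_j,a_j'$, and let $\xi=\sum\alpha_j\wedge\alpha_j'\in\Lambda^2\mathcal H$. Denote by $\omega(t)$ the corresponding two-form on $M$, which is exact. Choose $\beta(0)$ with $d\beta(0)=\omega(0)$, and solve
\[
\partial_t\beta=d\dv\beta+\sum_j\big((\dv\alpha_j)\alpha_j'-(\dv\alpha_j')\alpha_j\big).
\]
To do so, let $\beta_1$ be $\beta(0)$ plus the time integral of the last sum, and take $\beta=\beta_1+dv$, where $\Box v=\dv\beta_1$ and $v(0)=0$. Then $d\beta=\omega$ for all $t$. The identity $(d\dv\beta)_l=\Delta\beta_l-Ric(\beta)_l-\nabla^i\omega_{il}$ gives
\begin{equation}\label{beta1}
\Box|\beta|^2=-2|\nabla\beta|^2+2\langle\gamma,\beta\rangle,\qquad\gamma=\sum_j\big(\nabla_{\alpha_j'}\alpha_j-\nabla_{\alpha_j}\alpha_j'\big).
\end{equation}
Cartan's formula gives
\begin{equation}\label{beta2}
D_t\beta=d\dv_f\beta+\Sigma,\qquad\Sigma=\sum_j\big((\dv_f\alpha_j)\alpha_j'-(\dv_f\alpha_j')\alpha_j\big).
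\end{equation}

Let $B(t)=\|\beta\|^2$. Let $N(t)$ be the squared norm of $\xi$ for the inner product that $L^2(\nu_t)$ induces on $\Lambda^2\mathcal H$. By Lemma \ref{forms}, these inner products are uniformly equivalent for $t\in[T,2T]$. The forms $\omega$, $\gamma$ and $\Sigma$ depend linearly on $\xi$, so we can compute them in a basis $(e_i)$ of $\mathcal H$ that is orthonormal at time $T$. On $[T,2T]$, this gives
\begin{equation}\label{sources}
|\gamma|\le C\sqrt{N(T)}\sum_i|\nabla e_i|,\qquad|\Sigma|\le C\sqrt{N(T)}\sum_i|\dv_fe_i| .
\end{equation}
At time $T$, the matrix $(\langle e_i,e_j\rangle)$ has $\nu_T$-average $\mathrm{Id}$, and by Lemma \ref{forms} it is at most $(1+o(1))\mathrm{Id}$ at every point. So its $L^1(\nu_T)$-distance from $\mathrm{Id}$ is $o(1)$, and
\begin{equation}\label{omega}
\|\omega(T)\|^2=(1+o(1))N(T).
\end{equation}
Here the norm on two-forms is normalized so that a wedge of two orthonormal covectors has length one.

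\begin{lma}\label{BN}
For large $T$, we have $TN(T)\le CB(T)$.
\end{lma}

\begin{proof}
Since $2|\nabla\beta|^2\ge|\omega|^2$, (\ref{beta1}) and (\ref{omega}) give $B'\le-cN(T)+2\|\gamma\|\sqrt B$ on $[T,2T]$. Let $\ell=\int_T^{qT}\|\gamma\|\,dt$. Then $\sqrt B\le\sqrt{B(T)}+\ell$ on $[T,qT]$, and integration yields
\[
c(q-1)TN(T)\le2B(T)+3\ell^2 .
\]
By (\ref{sources}) and Lemma \ref{forms}, $\ell^2\le\big(C\sqrt{q-1}+o(1)\big)(q-1)TN(T)$. It remains to fix $q$ close to $1$.
\end{proof}

So either $B$ grows or $N$ decays. We now show that the first requires positive eigenvalues of $A$ and the second negative ones. Write $A=A_+-A_-$ for the decomposition into positive and negative parts.

\begin{lma}\label{rates}
As $T\to\infty$,
\begin{align*}
\log B(T)&\le2\int_1^T\|A_+\|\,dt+o(\log T),\\
\log N(T)&\ge-2\sqrt{2/m}\int_1^T\|A_-\|\,dt-o(\log T).
\end{align*}
\end{lma}

\begin{proof}
Note that $\int_1^T\|A\|\,dt=O(\log T)$ by (\ref{Abounds}). Let $b(t)=\sup_M|\beta|$. By (\ref{beta1}) and Kato's inequality, $\Box|\beta|\le|\gamma|$. We integrate this against $\nu_{x,qT;t}$ over $[T,qT]$. Since $\Box|e_i|^2=-2|\nabla e_i|^2$, we have $\int_T^{qT}\!\int|\nabla e_i|^2d\nu_{x,qT;t}\,dt\le1$ for large $T$. So (\ref{mix}), (\ref{sources}) and Lemma \ref{BN} give
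\[
b(qT)\le\big(1+C\sqrt{q-1}\big)\sqrt{B(T)}+o(1)\,b(T).
\]
Given $\eta\in(0,\frac12)$, choose $q$ and $T_0\ge1$ so that $b(qT)\le(1+\eta)\sqrt{B(T)}+\frac\eta2b(T)$ for $T\ge T_0$. Let $\hat B(t)$ be the larger of $\max_{[1,t]}B$ and $\max_{[1,qT_0]}b^2$. By induction over the intervals $[q^jT_0,q^{j+1}T_0]$, we have $b\le(1+2\eta)\hat B^{1/2}$ for all $t\ge1$.

By (\ref{gauge}) and (\ref{beta2}), $B'\le2\big(b\|A_+\|+\|\Sigma\|\big)\sqrt B$. Therefore, almost everywhere,
\[
(\log\hat B)'\le2(1+2\eta)\|A_+\|+2\|\Sigma\|\hat B^{-1/2}.
\]
By (\ref{sources}) and Lemmas \ref{forms} and \ref{BN}, $\int_T^{2T}\|\Sigma\|\,dt\le o(1)\sqrt{B(T)}$. So the last term contributes $o(\log T)$ to $\log\hat B(T)$. Since $\eta$ is arbitrary, the first inequality follows.

For the second, let $G(t)$ be the Gram determinant of $\alpha_1,\alpha_1',\dots,\alpha_m,\alpha_m'$ in $L^2(\nu_t)$. In a suitable $L^2(\nu_t)$-orthonormal basis $e_1,\dots,e_{2m}$ of their span, $\xi=\sum\lambda_je_{2j-1}\wedge e_{2j}$. Then $N=\sum\lambda_j^2$, and computing $\xi^m$ in both bases gives $G=\prod\lambda_j^2$. Hence $N\ge G^{1/m}$. By (\ref{Eprime}),
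\[
(\log G)'=2\int_M\Big\langle A,\sum_ie_i\otimes e_i\Big\rangle d\nu-2\sum_i\|\dv_fe_i\|^2 .
\]
The tensor $\sum e_i\otimes e_i$ is nonnegative and has rank at most $2m$. By Lemma \ref{forms}, its eigenvalues are at most $1+o(1)$. So the first term is at least $-2(1+o(1))\sqrt{2m}\,\|A_-\|$. For $t\in[T,2T]$, the last sum is at most a constant times the same sum for a basis that is orthonormal at time $T$. By Lemma \ref{forms}, its integral over $[T,2T]$ is $o(1)$. Integrating and dividing by $m$, we get the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cup}]
We have $\|A_+\|^2+\|A_-\|^2=\|A\|^2$. So Lemmas \ref{BN} and \ref{rates} give
\[
\log T\le2\sqrt{1+2/m}\int_1^T\|A\|\,dt+o(\log T).
\]
On the other hand, by (\ref{Abounds}),
\[
\int_1^T\|A\|\,dt\le\Big(\log T\int_1^Tt\|A\|^2dt\Big)^{1/2}\le\Big(\sqrt{\kappa/2}+o(1)\Big)\log T .
\]
Hence $1\le2\kappa(1+2/m)$, that is, $\kappa\ge\frac m{2m+4}$.
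\end{proof}

\appendix
\section{The extremal examples}

The following locally homogeneous solutions are well known; see for instance \cite{lott1} for the low-dimensional cases. Each can be multiplied by a flat torus without changing its rate of volume growth.

\begin{exam}
The Sol solution $e^{2z}dx^2+e^{-2z}dy^2+(1+4t)\,dz^2$ descends to the mapping torus of a hyperbolic automorphism of $T^2$. The fundamental group has exponential growth, the blowdown limit is a circle, and $V(t)=V(0)\sqrt{1+4t}$. So Theorem \ref{growth}(3) is sharp, and so is Theorem \ref{nlc} for $k=1$ and $n\ge3$. For $k\ge2$, the product of a closed hyperbolic $k$-manifold and a flat $(n-k)$-torus shows that Theorem \ref{nlc} is sharp.
\end{exam}

\begin{exam}
On a compact quotient of the Heisenberg group of dimension $2m+1$, let $\vartheta=dz+\sum x_j\,dy_j$ and $s=1+(m+2)t$. Then
\[
g(t)=s^{\frac1{m+2}}\sum_{j=1}^m\left(dx_j^2+dy_j^2\right)+s^{-\frac m{m+2}}\,\vartheta^2
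\]
is a Ricci flow with $V(t)=V(0)\,s^{m/(2m+4)}$, and the form $\sum dx_j\wedge dy_j=d\vartheta$ is exact. So Theorem \ref{cup} is sharp for every $m$, and Theorem \ref{growth}(2) is sharp as well.

This example also shows that the scale $\sqrt t$ in Theorem \ref{nlc} matters. For $m=1$, a ball whose radius $r$ is a small multiple of $t^{1/6}$ is almost flat and close to a ball in $\R^2$. Its volume is of order $t^{-1/6}r^2$, so at this scale the fibers do shrink.
\end{exam}

\end{document}
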